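\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\C{{\mathbf C}}
\def\Z{{\mathbf Z}}
\def\R{{\mathbf R}}
\def\P{{\mathbf P}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cT{\mathcal{T}}
\def\fm{\mathfrak{m}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{On discriminants, log canonical thresholds and multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gabrielov--Khovanskii problem asks how large the multiplicity of a solution
of $m$ analytic equations in $m$ unknowns can be, if the equations are general
subject to $a$ conditions. We show that it is at most $(m-1)!\,(a+1)$, and that
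the constant $(m-1)!$ is optimal in every dimension. We also find the optimal
constant for Milnor numbers of complete intersections of any codimension. These
results follow from an asymptotically sharp bound for the log canonical
thresholds of discriminants and resultants. Finally, we compute the log canonical
threshold of the discriminant of any very ample line bundle on an abelian variety.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
For a holomorphic germ $f\colon(\C^m,0)\to(\C^m,0)$, the multiplicity of the
solution $0$ of the system $f=0$ is $\dim_\C\cO_{\C^m,0}/(f_1,\dots,f_m)$. It
equals $1$ for general $f$, and it grows when conditions are imposed on the
Taylor coefficients of $f$. How large can it be forced to be by $a$ conditions?

This question arose in the work of Gabrielov and Khovanskii on Noetherian
functions \cite{GK}. For fixed $m$, their bound grows like $a^{1+\ln m}$.
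Pukhlikov \cite{Puk12,Puk15}, who named the problem after them, proved bounds of
the form $e^{O(\sqrt a)}$ when $a$ is small compared with $m$. For $m=2$ the
answer is $a+1$, by the work of Brian\c{c}on \cite{Bri} and Iarrobino \cite{Iar}
on the punctual Hilbert scheme. For $m\geq3$ this formula fails, because some
families of complete intersections are larger than the family of curvilinear
schemes (see \cite{Gra}). As far as we know, the asymptotic behavior in $a$ had
not been determined for any $m\geq3$.

If one variable is regarded as a parameter, then $f$ becomes an arc in the space
of systems of $m$ equations in $m-1$ unknowns. Its multiplicity is bounded by the
order of contact of this arc with the resultant. This leads to the problem of
finding the log canonical thresholds of resultants and, more generally, of
discriminants. For the discriminant of a simple singularity with Coxeter number
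$h$, the threshold is $\frac12+\frac1h$ by Opdam's computation of the
$b$-function \cite{Opd}. That computation depends on a finite reflection group,
which is not available for general singularities.

\subsection{Main Results}
Let $m\geq2$ and $1\leq k\leq m$. For a germ $f\colon(\C^m,0)\to(\C^k,0)$, let
$\mu(f)$ be the Milnor number if $f$ defines an isolated complete intersection
singularity (ICIS) of codimension $k$, and put $\mu(f)=\infty$ otherwise. When
$k=m$, the multiplicity of $f$ is $\mu(f)+1$. Let $J^\ell$ be the affine space of
$\ell$-jets of such germs. For an irreducible closed subset $B\subseteq J^\ell$, put
\[
\mu(B)=\min\{\mu(f)\mid j^\ell f\in B\}.
\]
This is the Milnor number of a general germ satisfying the conditions $B$. Let
$M_{m,k}(a)$ be the supremum of $\mu(B)$ over all $\ell$ and all $B$ of
codimension at most $a$.

Our first theorem determines the growth of this function. The case $k=m$ solves
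the Gabrielov--Khovanskii problem asymptotically in every dimension.

\begin{thm}\label{thm:GK}
For every $a\geq0$ we have
\[
M_{m,k}(a)+1\leq (m-1)!\binom mk\,(a+1).
\]
Moreover, $M_{m,k}(a)=(m-1)!\binom mk\,a+O(a^{1-1/m})$ as $a\to\infty$.
\end{thm}

For $k=1$, the leading term can also be obtained from Lech's inequality
\cite{Lech} and the description of $\mu$-constant families by integral
dependence (see \cite{Tei}). For $m=k=2$, the inequality is the bound of
Brian\c{c}on and Iarrobino. In terms of Hilbert schemes, the case $k=m$ reads as
follows.

\begin{cor}\label{cor:hilb}
Let $H_e$ be the locus of complete intersection ideals in the Hilbert scheme of
ideals of colength $e$ in $\cO_{\C^m,0}$. Then
\[
\dim H_e\leq\Big(m-\frac1{(m-1)!}\Big)e-(m-1),
\]
and the coefficient of $e$ is optimal.
\end{cor}

We deduce these results from a theorem on discriminants. Let $n\geq1$, $d\geq2$
and $1\leq k\leq n+1$. Let $\Delta_{n,k,d}$ be the discriminant of a system of
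$k$ forms of degree $d$ on $\P^n$ (see Section~\ref{subsec:disc}). For $k=1$ it
is the usual discriminant of a form, and for $k=n+1$ it is the resultant. We
write $\lct(P)$ for the log canonical threshold of a polynomial $P$ on the whole
affine space.

\begin{thm}\label{thm:lct}
We have
\[
\frac1{n!\binom{n+1}k}\ \leq\ \lct(\Delta_{n,k,d})\ \leq\
\frac{\binom{n+d}n}{\binom{n+1}k\,d^{k-1}(d-1)^{n+1-k}}.
\]
In particular, $\lct(\Delta_{n,k,d})$ converges to the lower bound as $d\to\infty$.
\end{thm}

The lower bound is independent of $d$, so it has a local counterpart.

\begin{thm}\label{thm:versal}
Let $1\leq k\leq n$, and let $D$ be the reduced discriminant of a versal
deformation of a singular ICIS of codimension $k$ in $\C^n$. Then
\[
\lct_0(D)\geq\frac1{n!\binom{n+1}k},
\]
and this number is the infimum of $\lct_0(D)$ over all such singularities.
\end{thm}

For hypersurfaces in $\C^n$ the constant is $1/(n+1)!$. Our last theorem shows
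that this value is attained by the discriminants of abelian varieties.

\begin{thm}\label{thm:abelian}
Let $L$ be a very ample line bundle on an abelian variety $X$ of dimension $n$,
and let $\Delta$ be the reduced polynomial on $H^0(X,L)$ defining the dual
variety $X^\vee\subseteq|L|$. Then
\[
\lct(\Delta)=\frac1{(n+1)!}.
\]
In particular, $\big(|L|,\frac1{(n+1)!}X^\vee\big)$ is a log canonical
Calabi--Yau pair.
\end{thm}

We do not determine the exact values of $M_{m,k}(a)$ or $\lct(\Delta_{n,k,d})$
in general. Note also that Theorem~\ref{thm:GK} concerns germs, with no bound on
the degrees of the equations. It does not replace Pukhlikov's estimates, which
treat polynomials of a given degree and are better when $m$ is large compared
with $a$.

\subsection{Strategy of the proof}
The log canonical threshold can only decrease under degeneration to an initial
monomial; see \cite{dFEM} for a use of this principle for ideals. For
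Theorem~\ref{thm:lct}, we therefore look for an initial monomial of the
discriminant whose exponents are bounded independently of $d$. By the work of
Gelfand, Kapranov and Zelevinsky \cite{GKZ}, initial monomials come from
triangulations. We use a triangulation of $\R^n$ which is invariant under
lattice translations. It replaces a multiple of the discriminant by a product of
$k\times k$ minors. Choosing a term in each minor in a translation invariant way
spreads the total degree almost evenly among the variables, which is why the
resulting constant is optimal.

Theorem~\ref{thm:GK} then follows from Musta\c{t}\u{a}'s description of log
canonical thresholds by jets and the L\^e--Greuel formula.

The proof of Theorem~\ref{thm:abelian} is different. We express a log
discrepancy as the order of a determinant of derivatives of the universal
section. These derivatives are integral over the ideal of the singular scheme.
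Stability of the Chow form then compares the determinant with the discriminant.

\subsection{Outline}
Section~\ref{sec:pre} states the known results that we use.
Theorem~\ref{thm:lct} is proved in Section~\ref{sec:initial}. In
Section~\ref{sec:app} we deduce Theorem~\ref{thm:versal}, Theorem~\ref{thm:GK}
and Corollary~\ref{cor:hilb}. Section~\ref{sec:abelian} treats abelian varieties,
and also improves the lower bound of Theorem~\ref{thm:lct} when $k=1$.

\section{Preliminaries}\label{sec:pre}

\subsection{Convention and Notation}
We work over $\C$. We denote by $V_d$ the space of polynomials of degree at most
$d$ in $x=(x_1,\dots,x_n)$. Homogenizing with a variable $x_0$, we identify it
with $H^0(\P^n,\cO(d))$. The coordinates on $V_d^k$ are the coefficients
$a_{i,\alpha}$ of $f_i=\sum_\alpha a_{i,\alpha}x^\alpha$. We put
$[k]=\{1,\dots,k\}$, and write $P\doteq P'$ if two polynomials differ by a
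nonzero constant factor.

\subsection{Log canonical thresholds}
For a prime divisor $E$ on a smooth birational model $Y\to\C^N$, let
$A(E)=1+\ord_E(K_{Y/\C^N})$. For a nonconstant polynomial $P$,
\[
\lct(P)=\inf_E\frac{A(E)}{\ord_E(P)}.
\]
The local threshold $\lct_p(P)$ is obtained by restricting to those $E$ whose
center contains $p$. It depends only on the analytic germ of $P$, is unchanged by
pullback under a submersion, and does not decrease when $P$ is replaced by a
factor.

Give the coordinates nonnegative integer weights $w_i$, and suppose that $P$ is
weighted homogeneous of weight $\omega>0$. The corresponding monomial valuation
shows that
\begin{equation}\label{eq:weights}
\lct_p(P)\leq\frac1\omega\sum_i w_i
\end{equation}
at every point $p$ where the coordinates of positive weight vanish. In the other
direction we have the following standard bound.

\begin{lem}\label{lem:vertex}
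If $P$ is homogeneous and $u=(u_1,\dots,u_N)$ is a vertex of its Newton polytope,
then $\lct(P)\geq1/\max_iu_i$.
\end{lem}
\begin{proof}
By homogeneity, $\lct(P)=\lct_0(P)$. Choose $w\in\Z^N$ whose minimum on the
Newton polytope is attained only at $u$. The polynomials
$s^{-\langle w,u\rangle}P(s^{w_1}z_1,\dots,s^{w_N}z_N)$ have threshold
$\lct_0(P)$ at the origin for $s\neq0$. At $s=0$ they specialize to a nonzero
multiple of $z^u$. We conclude by lower semicontinuity of the threshold \cite{DK}.
\end{proof}

\begin{thm}[\cite{Mus}]\label{thm:jets}
For $1\leq q\leq r+1$, the locus
\[
\{\gamma\in(\C[t]/(t^{r+1}))^N\mid P(\gamma)\equiv0 \bmod t^q\}
\]
has codimension at least $q\cdot\lct(P)$.
\end{thm}

\subsection{Milnor numbers}\label{subsec:milnor}
We refer to \cite{Loo} for the theory of ICIS. The Milnor number is upper
semicontinuous, and it vanishes exactly for smooth germs.

Put $m=n+1$, and write the coordinates on $\C^m$ as $(x,t)$. Let $\fm$ be the
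maximal ideal of $\cO=\cO_{\C^m,0}$. For $f\in\fm^{\oplus k}$, let $I_f$ be
generated by $f_1,\dots,f_k$ and the $k\times k$ minors of
$(\partial f_i/\partial x_j)$. There are no minors if $k=m$. Put
\[
\lambda(f)=\dim_\C\cO/I_f.
\]
For $k<m$, this number is finite exactly when both $f$ and $f|_{t=0}$ define
ICIS. In that case the L\^e--Greuel formula \cite[Ch.~5]{Loo} says that
\begin{equation}\label{eq:LG}
\lambda(f)=\mu(f)+\mu(f|_{t=0}).
\end{equation}
For $k=m$ the formula holds if we interpret the last term as $1$. If $f$ is
singular, so is $f|_{t=0}$. Hence in all cases
\begin{equation}\label{eq:mulambda}
\mu(f)\geq1\quad\Longrightarrow\quad\lambda(f)\geq\mu(f)+1.
\end{equation}
By Nakayama's lemma, $\lambda(f)\leq r$ if and only if
$\dim\cO/(I_f+\fm^{r+1})\leq r$. This is a Zariski open condition on the
$(r+1)$-jet of $f$.

\subsection{Discriminants of systems}\label{subsec:disc}
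Consider the systems $f\in V_d^k$ which have a common zero in $\P^n$ at which
$df_1,\dots,df_k$ are linearly dependent. Equivalently, the section
$\sum y_if_i$ of $\cO(d,1)$ on $\P^n\times\P^{k-1}$ has a singular zero. Thus
these systems form the cone over the dual variety of $\P^n\times\P^{k-1}$.

For $d\geq2$ and $k\leq n+1$ this cone is an irreducible hypersurface. Its
reduced equation is $\Delta=\Delta_{n,k,d}$, and
\begin{equation}\label{eq:degree}
\deg\Delta=k\binom{n+1}k\,d^{k-1}(d-1)^{n+1-k};
\end{equation}
see \cite{Ben}. The polynomial $\Delta$ is invariant under $\mathrm{SL}_{n+1}$,
and in particular under translations of $x$. By biduality \cite[Ch.~1]{GKZ}, a
general system with $\Delta(f)=0$ has exactly one singular point.

\subsection{Principal $A$-determinants}
Let $A$ be a finite set of lattice points with convex hull $Q$, and let $X_A$ be
the associated projective toric variety. The $A$-discriminant $\Delta_A$ is the
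reduced equation of the dual variety of $X_A$ if that variety is a hypersurface,
and is $1$ otherwise. If $A=\{\alpha\}$, then $\Delta_A=a_\alpha$. A generic
weight $w\in\R^A$ induces a triangulation $T_w$ of $Q$, given by the lower faces
of the convex hull of the graph of $w$. We write $\ini_w$ for the term of
smallest weight.

We need two properties of the principal $A$-determinant $E_A$, which is a
homogeneous polynomial in the variables $a_\alpha$ for $\alpha\in A$.

\begin{thm}[{\cite[Ch.~10, Theorems 1.2 and 1.4]{GKZ}}]\label{thm:GKZ}\mbox{}
\begin{enumerate}
\item[(a)] If $X_A$ is smooth, then $E_A\doteq\prod_\Gamma\Delta_{A\cap\Gamma}$,
where $\Gamma$ runs over the nonempty faces of $Q$, including $Q$.
\item[(b)] For generic $w$,
\[
\ini_wE_A\doteq\prod_{\sigma}\Big(\prod_{\alpha\text{ vertex of }\sigma}
a_\alpha\Big)^{\Vol(\sigma)},
\]
where $\sigma$ runs over the maximal simplices of $T_w$, and $\Vol$ is the
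normalized volume for the affine lattice generated by $A$.
\end{enumerate}
\end{thm}

\section{Initial monomials of the discriminant}\label{sec:initial}

Let $A=\{\alpha\in\Z^n_{\geq0}\mid|\alpha|\leq d\}$. In the lattice coordinates
$y_j=\alpha_j+\dots+\alpha_n$, its convex hull is
\[
Q=\{d\geq y_1\geq\dots\geq y_n\geq0\}.
\]
The hyperplanes $y_i=c$ and $y_i-y_j=c$, for $c\in\Z$, cut $\R^n$ into unimodular
simplices. This is the Freudenthal triangulation. Its maximal simplices are
indexed by a point $v_0\in\Z^n$ and a permutation $\pi\in S_n$, and have vertices
\begin{equation}\label{eq:chain}
v_j=v_0+e_{\pi(1)}+\dots+e_{\pi(j)},\qquad0\leq j\leq n.
\end{equation}
The polytope $Q$ is a union of such simplices. Let $\cT$ be the set of those
contained in $Q$, and identify each $\tau\in\cT$ with its set of vertices.

Let $h$ be the sum of the absolute values of the equations of the above
hyperplanes which meet $Q$. It is a convex function whose domains of linearity in
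$Q$ are the members of $\cT$. Put $\rho(y)=y_1+\dots+y_n$, so that
$\rho(v_j)=\rho(v_0)+j$.

We regard a nonempty subset $I\subseteq[k]$ as the vertex set of a unimodular
simplex $S_I$. Then $A\times I$ is a lattice configuration with toric variety
$\P^n\times\P^{|I|-1}$, and its variables are the $a_{i,\alpha}$ with $i\in I$.
Give $a_{i,\alpha}$ the weight
\[
w(\alpha,i)=h(\alpha)+\varepsilon w'(\alpha,i),
\]
where $w'$ is a small generic perturbation of $-i\rho(\alpha)$, and
$\varepsilon>0$ is sufficiently small. This weight has two properties.
\begin{enumerate}
\item[(W1)] For every $I$, the induced triangulation of $Q\times S_I$ is the
union of the triangulations induced by $w$ on the configurations $\tau\times I$,
for $\tau\in\cT$. Indeed, these configurations span the cells of the subdivision
induced by $h$, and $\varepsilon$ is small.
\item[(W2)] If $\tau$ is given by \eqref{eq:chain} and $j_1<\dots<j_k$, then
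\[
\ini_w\det(a_{i,v_{j_l}})_{1\leq i,l\leq k}=\prod_{i=1}^ka_{i,v_{j_i}}.
\]
Indeed, all terms of the determinant have the same $h$-weight. By the
rearrangement inequality, $\sum_ii\rho(v_{j_{\sigma(i)}})$ attains its maximum
over $\sigma\in S_k$ only at the identity.
\end{enumerate}

\begin{prop}\label{prop:monomial}
There is a homogeneous polynomial $D$ on $V_d^k$, divisible by $\Delta_{n,k,d}$,
such that
\begin{equation}\label{eq:monomial}
\ini_wD\doteq\prod_{\tau\in\cT}\ \prod_{0\leq j_1<\dots<j_k\leq n}\
\prod_{i=1}^ka_{i,v_{j_i}(\tau)}.
\end{equation}
\end{prop}
\begin{proof}
Let $A'$ be either $A$ or one of the $\tau\in\cT$. For nonempty $J\subseteq[k]$, put
\[
D_{A',J}=\prod_\Gamma\Delta_{(A'\cap\Gamma)\times J},
\]
where $\Gamma$ runs over the nonempty faces of the convex hull of $A'$. The faces
of a product are products of faces, and $X_{A'\times I}$ is smooth. Hence
Theorem~\ref{thm:GKZ}(a) gives
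\begin{equation}\label{eq:factor}
E_{A'\times I}\doteq\prod_{\emptyset\neq J\subseteq I}D_{A',J}.
\end{equation}
Each $\tau$ is unimodular, so $\tau\times I$ and $A\times I$ generate the same
affine lattice. By (W1) and Theorem~\ref{thm:GKZ}(b),
\[
\ini_wE_{A\times I}\doteq\prod_{\tau\in\cT}\ini_wE_{\tau\times I}.
\]
Substitute \eqref{eq:factor} on both sides. Since $\ini_w$ is multiplicative,
induction on $|I|$ allows us to cancel the factors with $J\neq I$. We obtain
\begin{equation}\label{eq:cancel}
\ini_wD_{A,I}\doteq\prod_{\tau\in\cT}\ini_wD_{\tau,I}.
\end{equation}

Take $D=D_{A,[k]}$. Its factor for $\Gamma=Q$ is $\Delta_{n,k,d}$. To compute the
right side of \eqref{eq:cancel}, let $\Gamma$ be a face of $\tau$ with $r$
vertices. The corresponding toric variety is the Segre variety
$\P^{r-1}\times\P^{k-1}$. Its dual consists of the matrices which do not have
maximal rank. This is a hypersurface exactly when $r=k$, and its equation is then
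the determinant. Thus $D_{\tau,[k]}$ is the product of all $k\times k$ minors of
$(a_{i,\alpha})_{i\in[k],\,\alpha\in\tau}$. Now (W2) gives \eqref{eq:monomial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lct}]
Fix a variable $a_{i,\alpha}$. For each permutation $\pi$ and each choice of
$j_1<\dots<j_k$, the condition $v_{j_i}=\alpha$ determines $v_0$ in
\eqref{eq:chain}, and hence determines $\tau$. So the exponent of $a_{i,\alpha}$
in \eqref{eq:monomial} is at most $n!\binom{n+1}k$. By Lemma~\ref{lem:vertex},
\[
\lct(\Delta_{n,k,d})\geq\lct(D)\geq\frac1{n!\binom{n+1}k}.
\]
The upper bound is $\dim V_d^k/\deg\Delta$, by \eqref{eq:degree}, and follows
from \eqref{eq:weights} with all weights equal to $1$.
\end{proof}

\section{Applications of Theorem~\ref{thm:lct}}\label{sec:app}

\subsection{Versal deformations}
Every versal deformation of an ICIS is the pullback of the miniversal one by a
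submersion, and its discriminant is a hypersurface \cite[Ch.~4 and 6]{Loo}. Hence
the threshold in Theorem~\ref{thm:versal} can be computed on any versal
deformation.

\begin{proof}[Proof of Theorem~\ref{thm:versal}]
By finite determinacy, we may assume that the singularity is defined at the
origin by some $f\in V_d^k$. For large $d$, the space $V_d^k$ surjects onto the
space of first order deformations of the singularity. Then $(V_d^k,f)$ is the
base of a versal deformation. Its discriminant $D$ is contained in
$\{\Delta=0\}$, so a reduced equation of $D$ divides the germ of $\Delta$ at $f$.
The inequality now follows from Theorem~\ref{thm:lct}.

For optimality, let $f$ consist of $k$ general forms of degree $d$ in
$x_1,\dots,x_n$. The origin is the only singular point of the subscheme of $\P^n$
defined by $f$. By properness of $\P^n$, we have $D=\{\Delta=0\}$ near $f$. Give
$a_{i,\alpha}$ the weight $d-|\alpha|$, which corresponds to rescaling $x_0$. The
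sum of the weights is $d\dim V_d^k/(n+1)$. Since $\Delta$ is homogeneous and
$\mathrm{SL}_{n+1}$-invariant, it has weight $d\deg\Delta/(n+1)$. Thus
\eqref{eq:weights} gives
\[
\lct_f(D)\leq\dim V_d^k/\deg\Delta.
\]
The right side tends to $1/\big(n!\binom{n+1}k\big)$ as $d\to\infty$.
\end{proof}

\subsection{The upper bound for Milnor numbers}
We use the notation of Section~\ref{subsec:milnor}, with $m=n+1$. A tuple
$f(x,t)$ of polynomials of degree at most $d$ in $x$ defines an arc
$\gamma_f(t)=f(\,\cdot\,,t)$ in $V_d^k$. Let
\[
\Sigma\subseteq\C^n\times V_d^k
\]
be defined by the $k$ universal equations and the $k\times k$ minors of their
Jacobian matrix with respect to $x$.

\begin{lem}\label{lem:contact}
If $f(0,0)=0$ and $\lambda(f)<\infty$, then $\ord_t\Delta(\gamma_f)\geq\lambda(f)$.
\end{lem}
\begin{proof}
Translating the point of $\C^n$ to the origin identifies $\Sigma$ with the
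product of an affine space and the generic determinantal variety of $k\times n$
matrices of rank less than $k$. Thus $\Sigma$ is integral and Cohen--Macaulay, of
dimension $\dim V_d^k-1$. By Section~\ref{subsec:disc}, the projection
$\Sigma\to\{\Delta=0\}$ is birational.

We may assume $\lambda(f)\geq1$. Put $f_0=\gamma_f(0)$. The point $p=(0,f_0)$ is
isolated in its fiber, so the map of analytic germs $(\Sigma,p)\to(V_d^k,f_0)$ is
finite. By the Auslander--Buchsbaum formula, $\cO_{\Sigma,p}$ is the cokernel of
an injective square matrix $\Phi$ over $\cO_{V_d^k,f_0}$. The order of $\det\Phi$
along a component of its zero set is the generic length of this module there.
That length is $1$, because $\Sigma$ is reduced and maps birationally onto its
image. Hence $\det\Phi$ divides $\Delta$.

After pulling back along $\gamma_f$, the cokernel of $\Phi$ becomes $\cO/I_f$.
Therefore
\[
\lambda(f)=\ord_t\det\Phi(\gamma_f)\leq\ord_t\Delta(\gamma_f).\qedhere
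\]
\end{proof}

Since $k\leq m$, the next proposition implies the inequality in
Theorem~\ref{thm:GK}.

\begin{prop}\label{prop:upper}
Let $B\subseteq J^\ell$ be irreducible and closed of codimension $a$. If
$\mu(B)\geq1$, then
\[
\mu(B)+1\leq(m-1)!\binom mk\,(a+k-m+1).
\]
\end{prop}
\begin{proof}
Let $\lambda_0$ be the minimum of $\lambda(f)$ over the germs with
$j^\ell f\in B$. We first check that it is finite. Take a polynomial
representative of a point of $B$, and add to it $k$ general forms of degree
$\ell+1$. By Bertini's theorem, the resulting map is transverse to $0\in\C^k$ on
$\C^m\smallsetminus\{0\}$, and so is its restriction to
$\{t=0\}\smallsetminus\{0\}$. Hence its $\lambda$ is finite. By
\eqref{eq:mulambda}, we have $\lambda_0\geq\mu(B)+1$.

Choose $d\geq\max\{\ell,\lambda_0+1\}$. Let $W$ be the space of $k$-tuples of
polynomials of degree at most $d$ in $x$ and at most $d$ in $t$. It is the space
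of $d$-jets of arcs in $V_d^k$, and it surjects linearly onto
$(\cO/\fm^{d+1})^{\oplus k}$. Consider
\[
B^\circ=\{f\in W\mid f(0,0)=0,\ j^\ell f\in B,\ \lambda(f)=\lambda_0\}.
\]
The first two conditions define an irreducible closed subset of codimension
$a+k$. By Section~\ref{subsec:milnor}, $B^\circ$ is a nonempty open subset of it.

We claim that the map
\[
\C^n\times B^\circ\to W,\qquad(p,f)\mapsto g(x,t)=f(x-p,t),
\]
has finite fibers. Since $1\leq\lambda(f)<\infty$, the point $p$ is an isolated
point of the fiber of $\Sigma$ over $\gamma_g(0)$. There are finitely many such
points, and $p$ and $g$ determine $f$. This proves the claim, so the image has
codimension $a+k-n$.

By Lemma~\ref{lem:contact} and translation invariance of $\Delta$, every $g$ in
the image satisfies $\ord_t\Delta(\gamma_g)\geq\lambda_0$. Theorems
\ref{thm:jets} and \ref{thm:lct} now give
\[
a+k-n\geq\lambda_0\cdot\lct(\Delta_{n,k,d})\geq\frac{\mu(B)+1}{n!\binom{n+1}k}.
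\qedhere
\]
\end{proof}

\subsection{Sharpness}
The constant in Proposition~\ref{prop:upper} is approached by requiring all the
equations to vanish to the same high order. The following computation is
classical; see \cite{GH}.

\begin{lem}\label{lem:cone}
If $f_1,\dots,f_k\in\fm^q$, then $\mu(f)\geq\binom{m-1}{k-1}q^m-O(q^{m-1})$,
where the implied constant depends only on $m$.
\end{lem}
\begin{proof}
Assume $q\geq2$, and let $g$ consist of $k$ general forms of degree $q$. For
$k\leq j\leq m$, a superscript $(j)$ denotes restriction to the first $j$
coordinates. The ideal of $g^{(j)}$ considered in Section~\ref{subsec:milnor} is
generated by $k$ forms of degree $q$ and the $k\times k$ minors of a
$k\times(j-1)$ matrix of forms of degree $q-1$. It has finite colength. By
B\'ezout's theorem and the degree formula for determinantal varieties,
\[
\lambda(g^{(j)})=\binom{j-1}{k-1}q^k(q-1)^{j-k}.
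\]
Repeated use of \eqref{eq:LG} gives $\mu(g)=\binom{m-1}{k-1}q^m+O(q^{m-1})$.

Suppose next that $g$ is the part of degree $q$ of $f$. The germs
$f_s(z)=s^{-q}f(sz)$ form a deformation of $g$. The ideals of the $f_s^{(j)}$
define, near the origin of $\C^j\times\C$, a determinantal space of the expected
dimension one. It is Cohen--Macaulay and finite over the $s$-line, hence flat.
For $s\neq0$, its fiber is a dilation of the scheme defined by the ideal of
$f^{(j)}$. The origin is isolated in that scheme, so for small $s$ the fiber is
supported at the origin. Thus $\lambda(f^{(j)})=\lambda(g^{(j)})$ for all $j$,
and $\mu(f)=\mu(g)$.

For arbitrary $f$ with $\mu(f)<\infty$, the previous case applies to $f+sg$ for
small $s\neq0$. We conclude by upper semicontinuity of $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GK}]
It remains to bound $M_{m,k}(a)$ from below. The subset $\{0\}\subseteq J^{q-1}$
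has codimension
\[
a_q=k\binom{m+q-1}m-k=\frac k{m!}\,q^m+O(q^{m-1}).
\]
Let $q$ be maximal with $a_q\leq a$, so that $a=a_q+O(q^{m-1})$. Since
$\frac{m!}k\binom{m-1}{k-1}=(m-1)!\binom mk$, Lemma~\ref{lem:cone} gives
\[
M_{m,k}(a)\geq(m-1)!\binom mk\,a-O(a^{1-1/m}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hilb}]
Take $k=m$. An ideal $I\in H_e$ contains $\fm^e$, so whether a tuple generates
$I$ depends only on its $e$-jet. The jets which generate $I$ form a dense open
subset of $(I/\fm^{e+1})^{\oplus m}$, which has codimension $m(e-1)$ in $J^e$.
These subsets are disjoint for distinct $I$.

Let $I$ run over an irreducible component $H$ of $H_e$. The closure $B$ of the
union of these subsets is irreducible of codimension $m(e-1)-\dim H$. Having
multiplicity at least $e$ is a closed condition on the $e$-jet, so
$\mu(B)+1\geq e$. Theorem~\ref{thm:GK} gives
\[
e\leq(m-1)!\,\big(m(e-1)-\dim H+1\big),
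\]
which is the stated bound.

If $e=q^m$, a general $m$-tuple in $\fm^q$ generates an ideal of colength $e$.
The same dimension count then shows that
\[
\dim H_e\geq m(e-1)-a_q=\Big(m-\frac1{(m-1)!}\Big)e-O(e^{1-1/m}).\qedhere
\]
\end{proof}

\section{Dual varieties of abelian varieties}\label{sec:abelian}

\subsection{Notation}
In this section, $(X,L)$ is either an abelian variety of dimension $n$ with a
very ample line bundle, or $(\P^n,\cO(d))$ with $d\geq2$. Put $V=H^0(X,L)$,
$N=\dim V$ and $\delta=(L^n)$. Let $\Delta$ be the discriminant on $V$. Let $R$
be the Chow form of $X$, regarded as a polynomial of total degree $(n+1)\delta$
on $V^{n+1}$.

Let $\mathcal P$ be the bundle of $1$-jets of $L$. In the abelian case it is an
extension of $L$ by $L^{\oplus n}$, and we put $M=L$. For $\P^n$ it is
$M^{\oplus(n+1)}$, where $M=\cO(d-1)$. In both cases
\begin{equation}\label{eq:jet}
c(\mathcal P)=(1+c_1(M))^{n+1},\quad\text{and}\quad
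M,\ L-M,\ M\otimes\mathcal P^\vee\ \text{ are nef.}
\end{equation}

The theta group, respectively $\mathrm{SL}_{n+1}$, acts irreducibly on $V$. Hence
$R$ is semistable under $\mathrm{SL}(V)$, by a theorem of Kempf \cite[\S5]{Kem}.
That is, some $\mathrm{SL}(V)$-invariant homogeneous polynomial of positive
degree does not vanish at $R$. We will prove the following.

\begin{thm}\label{thm:chow}
We have $\lct(\Delta)\geq\dfrac N{(n+1)\delta}$.
\end{thm}

For $\P^n$, this gives $\lct(\Delta_{n,1,d})\geq\binom{n+d}n/\big((n+1)d^n\big)$.
It differs from the upper bound in Theorem~\ref{thm:lct} by the factor
$(1-1/d)^n$.

\subsection{Orders of resultants}
Let $(C,o)$ be a smooth pointed curve, and let $Z\to X\times C$ be a projective
birational morphism with $Z$ smooth. For a line bundle $H$ on $X$ and a divisor
$D$ on $Z$ supported over $o$, put
\[
e(H,D)=\sum_{j=0}^nD\cdot H^j\cdot(H-D)^{n-j}.
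\]

\begin{lem}\label{lem:order}
Let $\cE$ be a bundle of rank $n+1$ on $X$ with $c(\cE)=(1+c_1(H))^{n+1}$,
generated by a space of sections $W$. Suppose that the incidence variety in
$X\times W$ maps birationally onto a hypersurface with reduced equation $P$. Let
$s\colon C\to W$ be a morphism with $P(s)\neq0$ away from $o$. If the zero scheme
of $s$ on $Z$ is a divisor $D$, then $\ord_oP(s)=e(H,D)$.
\end{lem}
\begin{proof}
Localized top Chern classes commute with local complete intersection pullback and
with proper pushforward \cite[\S14.1]{Ful}. Hence $\ord_oP(s)$ is the degree of
the localized top Chern class of $s$, computed on $X\times C$ or on $Z$. By the
excess intersection formula, it equals $D\cdot c_n(\cE/\cO(D))$. Finally, the
part of degree $n$ of $(1+H)^{n+1}/(1+D)$ is $\sum_jH^j(H-D)^{n-j}$.
\end{proof}

\subsection{Finishing the proof}
Let $E$ be a prime divisor on a smooth birational model $Y\to V$. We regard this
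map as a section $F$ of $L$ on $X\times Y$. After shrinking $Y$ around the
generic point of $E$, there are \'etale coordinates $t,s_2,\dots,s_N$ with
$E=\{t=0\}$, and $\Delta(F)\neq0$ away from $E$. Put $\xi_1=t\partial_t$ and
$\xi_j=\partial_{s_j}$ for $j\geq2$.

Let $I$ be the ideal of the zero scheme of the $1$-jet of $F$ along $X$. In local
coordinates $x_i$ on $X$ and a local trivialization of $L$, it is generated by
$F$ and the $\partial F/\partial x_i$. The next lemma is a form of Teissier's
idealistic Bertini theorem \cite{Tei}.

\begin{lem}\label{lem:bertini}
After shrinking $Y$ further, each $\xi_jF$ is integral over $I$.
\end{lem}
\begin{proof}
Away from $E$ the ideal $I$ is trivial. Let $Z'\to X\times Y$ be a log resolution
of $\{tF=0\}$. By generic smoothness, we may assume that every stratum of the
resulting normal crossing divisor which lies over $E$ is smooth over $E$.

Let $z\in Z'$ lie over $E$. The forms $ds_j$ have no residues, and they restrict
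to independent forms on the smallest stratum through $z$. The form $dt/t$ has a
nonzero residue. Hence $dt/t,ds_2,\dots,ds_N$ are part of a local basis of
logarithmic forms at $z$. So $\xi_j$ lifts, near $z$, to a logarithmic vector
field $\eta$. Then $\eta(F)\in F\cO_{Z'}$, and the chain rule gives
\[
\xi_jF=\eta(F)-\sum_i\eta(x_i)\frac{\partial F}{\partial x_i}\in I\cO_{Z'}.
\]
Since $Z'\to X\times Y$ is proper and birational, this proves integral dependence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chow}]
We must show that $\ord_E\Delta\leq(n+1)\delta A(E)/N$. Let $o$ be a general point
of $E$, and let $C$ be the curve through $o$ on which the $s_j$ are constant. Then
$\ord_o\Delta(F|_C)=\ord_E\Delta$. Fix a basis of $V$, and let $g$ be the matrix
over $\cO_{C,o}$ with columns $\xi_jF|_C$. Its determinant is $t$ times the
Jacobian of $Y\to V$, so
\[
\ord_o\det g=A(E).
\]

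We first use semistability, as in Mumford's criterion \cite{Mum}. Let $\Psi$ be
an invariant of degree $r>0$ with $\Psi(R)\neq0$. Then
\[
\Psi(R\circ g)=(\det g)^{r(n+1)\delta/N}\,\Psi(R).
\]
Hence some coefficient of $R\circ g$ has order at most $(n+1)\delta A(E)/N$.
Therefore, for general $\C$-linear combinations $G_0,\dots,G_n$ of the columns of
$g$,
\begin{equation}\label{eq:semistable}
\ord_oR(G_0,\dots,G_n)\leq\frac{(n+1)\delta}N\,A(E).
\end{equation}

Shrink $C$ so that $R(G_0,\dots,G_n)\neq0$ away from $o$. Choose
$Z\to X\times C$ on which the zero schemes of the $1$-jet of $F|_C$ and of
$(G_0,\dots,G_n)$ are divisors $D$ and $D'$. Both are supported over $o$.
Integral dependence is preserved by pullback, and $Z$ is normal, so
Lemma~\ref{lem:bertini} gives $D'\geq D$. By Lemma~\ref{lem:order},
\[
\ord_E\Delta=e(M,D),\qquad\ord_oR(G_0,\dots,G_n)=e(L,D').
\]

The line bundle $M-D$ is a quotient of $M\otimes\mathcal P^\vee$, so it is nef
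over $C$ by \eqref{eq:jet}. Since $M$ and $L-M$ are nef and $D$ is effective, we
get $e(M,D)\leq e(L,D)$. The bundle $L-D$ is then nef over $C$, and $L-D'$ is
generated by the $G_i$. Thus
\[
e(L,D')-e(L,D)=\sum_{j=0}^n(D'-D)\cdot(L-D)^j\cdot(L-D')^{n-j}\geq0.
\]
It follows that $\ord_E\Delta\leq\ord_oR(G_0,\dots,G_n)$, and
\eqref{eq:semistable} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
For an abelian variety, $N=\delta/n!$ and
$\deg\Delta=c_n(\mathcal P)=(n+1)\delta$. Theorem~\ref{thm:chow} gives
$\lct(\Delta)\geq1/(n+1)!$, while \eqref{eq:weights} gives
$\lct(\Delta)\leq N/\deg\Delta=1/(n+1)!$. The pair
$\big(|L|,\frac1{(n+1)!}X^\vee\big)$ is log canonical because the map
$V\smallsetminus\{0\}\to|L|$ is smooth and surjective. It is Calabi--Yau because
$\deg X^\vee=(n+1)!\,N$.
\end{proof}

\end{document}
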